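# Decorrelation implies the local limit theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a decorrelation bound and aperiodicity together imply the mixing local limit theorem. No transfer operator, Markov structure or spectral gap is needed. As a consequence, Gouëzel's local limit theorem for nonuniformly partially hyperbolic skew-products holds for Hölder rather than $C^6$ observables, without the Federer condition and without exponential tails. The theorem also applies to all ergodic automorphisms of tori and nilmanifolds, to time-one maps of contact Anosov flows, and to strongly mixing sequences with a fast polynomial rate.

## 1. Introduction

### 1.1. Known results

Local limit theorems (LLT) for dependent sums are usually derived from a spectral gap [GH, AD]. For Markov chains they also follow from ellipticity or ψ-type mixing [DS, MPP]. For partially hyperbolic systems, the best results I know are the following.

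- Gouëzel [G1, Theorem 1.11] treats circle extensions of nonuniformly expanding maps. He assumes exponential tails, a uniform weak Federer property, and a $C^6$ observable. He also obtains the LLT for $C^6$ functions of the Farey random walk [G1, Theorem 1.2].
- Castorrini and Fernando [CF1] treat a class of partially hyperbolic endomorphisms of $\mathbb T^2$, with absolutely continuous measures and $C^r$ observables, $r\ge4$. They prove higher-order expansions in [CF2]. Both papers use a spectral gap.
- De Simoi and Liverani [DL] treat fast–slow systems, and Dolgopyat and Nándori [DN] treat time integrals along hyperbolic flows. For time-one maps of flows, [DDKN, §4.1] notes that the LLT is unknown in several cases.

The *central* limit theorem is known in much greater generality, under mixing or equidistribution hypotheses [D2, GS, BG]. We prove an LLT of this kind.

### 1.2. The general theorem

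Let $F$ be a measure-preserving map, not necessarily invertible, of a probability space $(\Omega,\mu)$. Write $E$ for the integral. Fix a pseudometric on $\Omega$, and let $\mathcal L$ be the algebra of bounded measurable Lipschitz functions, with $\|a\|=\sup|a|+\operatorname{Lip}a$. Hölder functions are covered by using the metric $\operatorname{dist}^\alpha$. We assume that the functions $a\circ F^j$ ($a\in\mathcal L$, $j\ge0$) generate the σ-algebra.

An *$R$-product* over an integer interval $I$ is a function $\prod_{j\in I}a_j\circ F^j$ with $|a_j|\le1$ and $\operatorname{Lip}a_j\le R$. Our hypothesis is a relative of condition (H) of [G2].

> **(D)** For every $R$ there is $C_R$ such that $|E(AB)-EA\,EB|\le C_RN^{-3}$ whenever $A,B$ are $R$-products over subintervals of $[0,N]$ at distance at least $N^{1/200}$.

We write **(D⁺)** if, for every $p$, this holds for $R=N^p$ with a constant depending only on $p$.

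Let $\psi\in\mathcal L$ be real with $E\psi=0$. Put
$$S_n=\sum_{j<n}\psi\circ F^j,\qquad \sigma^2=\lim_n ES_n^2/n,\qquad U_tf=e^{it\psi}\,f\circ F.$$
Each $U_t$ is an isometry of $L^2$. Let $\Gamma$ be the set of $t\in\mathbb R$ for which $U_t$ has an eigenfunction.

Under (D), $F$ is mixing (Lemma 1). Hence an eigenfunction of $U_\gamma$ has constant modulus, and the quotient of two of them is constant. For $\gamma\in\Gamma$ we write $U_\gamma\chi_\gamma=\lambda_\gamma\chi_\gamma$ with $|\chi_\gamma|=1$. We call $\psi$ *aperiodic* if $\Gamma=\{0\}$. This is equivalent to the definition in [G1]. Let $\mathfrak n$ be the density of $\mathcal N(0,\sigma^2)$.

**Theorem A.** *Assume (D), and let $f,g\in\mathcal L$. If $\psi$ is aperiodic, then $\sigma>0$ and, for every bounded interval $I$,*
$$\sqrt n\,E\big[f\,1_{\{S_n\in u+I\}}\,g\circ F^n\big]=\mathfrak n(u/\sqrt n)\,|I|\,Ef\,Eg+o(1)\tag{1}$$
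*uniformly in $u\in\mathbb R$.*

*More generally, suppose only that $\sigma>0$. Let $v\in L^1(\mathbb R)$ be continuous, with $\hat v(t)=\int e^{-itx}v(x)\,dx$ compactly supported. Then, uniformly in $u$,*
$$\sqrt n\,E\big[f\,v(S_n-u)\,g\circ F^n\big]=\mathfrak n(u/\sqrt n)\sum_{\gamma\in\Gamma}\hat v(\gamma)e^{-i\gamma u}\lambda_\gamma^n\,E(f\chi_\gamma)E(g\bar\chi_\gamma)+o(1),\tag{2}$$
*and the series converges absolutely.*

For example, let $(\xi_j)$ be a stationary sequence with strong mixing coefficients $\alpha(n)=O(n^{-600})$. On path space, with the pseudometric $1_{\xi_0\ne\xi_0'}$, condition (D) follows from the usual covariance inequality. So Theorem A applies to every bounded centred function of $\xi_0$.

### 1.3. Applications

**Skew-products.** Let $T$ be a map of a compact Riemannian manifold $X$. Let $Y\subset X$ be open and connected, with finite diameter in its length metric. Assume the following.

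1. There is an induced map $T_Y=T^r$ with a countable set $\mathcal H$ of inverse branches. Each $h\in\mathcal H$ is a $C^1$ diffeomorphism from $Y$ onto $h(Y)$, with $\|Dh\|\le\kappa^{-1}<1$. The sets $h(Y)$ partition $Y$ mod 0, and $r$ equals a constant $r(h)$ on $h(Y)$.
2. $T_Y$ preserves a fully supported probability $\mu_Y$, whose inverse Jacobian $J$ satisfies $\|D(\log J\circ h)\|\le C$.
3. $\|T^j\circ h\|_{C^1}\le C$ for $j\le r(h)$.
4. $r\in L^q(\mu_Y)$ for all $q<\infty$, and the resulting $T$-invariant probability $\tilde\mu$ is mixing.

Let $\phi\in C^1(X,\mathbb R)$ and $\phi_Y=\sum_{j<r}\phi\circ T^j$. As in [G1], assume there is no $C^1$ function $G$ for which $\phi_Y+G-G\circ T_Y$ is constant on each $h(Y)$.

**Theorem B.** *The map $F(x,\omega)=(Tx,\omega+\phi(x))$ of $X\times\mathbb S^1$, with the measure $\tilde\mu\otimes\mathrm{Leb}$, satisfies (D⁺) for every Hölder exponent. Hence (1) holds for every centred aperiodic Hölder function $\psi$.*

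This contains [G1, Theorem 1.11]. It lowers the regularity from $C^6$ to any $C^\alpha$, removes the Federer condition, and allows superpolynomial tails.

**The Farey walk.** Fix $\varpi>0$. Let $(X_k)$ be the Markov chain on $[0,1]\times\mathbb R/\varpi\mathbb Z$ that jumps from $(x,\omega)$ with equal probabilities to
$$\Big(\frac x{1+x},\,\omega+\log(1+x)\Big)\quad\text{or}\quad\Big(\frac1{2-x},\,\omega+\log(2-x)\Big).$$
These are the inverse branches of a skew-product $F$ preserving the product of Minkowski's measure and Lebesgue measure [G1].

**Theorem C.** *Let $\psi$ be a centred Hölder function with values in $\mathbb R^d$, such that $\langle t,\psi\rangle$ is aperiodic for every $t\neq0$. Let $\mathfrak n$ be the Gaussian density with the asymptotic covariance of $\psi$. For every box $I$, uniformly in $u\in\mathbb R^d$ and in the starting point $z$,*
$$n^{d/2}\,\mathbb P_z\Big(\sum_{k=1}^n\psi(X_k)\in u+I\Big)=\mathfrak n(u/\sqrt n)\,|I|+o(1).$$

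**Diffeomorphisms.** Let $F$ be a diffeomorphism of a compact manifold, preserving $\mu$. Say that $F$ has *product charts* if the manifold is covered by finitely many bi-Hölder charts $(-1,1)^{d_1}\times(-1,1)^{d_2}$ with the following properties. The measure $\mu$ has a Hölder density in each chart. Moreover, for some $C,\beta$ and all $j\ge0$,
$$\operatorname{dist}(F^{\mp j}x,F^{\mp j}y)\le C(1+j)^\beta\operatorname{dist}(x,y),$$
with $F^{-j}$ when $x,y$ lie on one horizontal plaque and $F^j$ when they lie on one vertical plaque.

**Theorem D.** *If $F$ has product charts and is exponentially mixing for Hölder functions, then it satisfies (D⁺). In particular, (1) holds for all centred aperiodic Hölder observables of:*

- *ergodic automorphisms of tori and compact nilmanifolds;*
- *time-one maps of frame flows of closed hyperbolic manifolds;*
- *time-one maps of $C^4$ contact Anosov flows, with the contact volume.*

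To my knowledge Theorems A–D are new. They give no error rates, so they do not replace the quantitative estimates for smooth observables in [G1, CF2]. The exponents in (D) are not optimized.

### 1.4. Method

The characteristic function of $S_n$ is the mean of a Birkhoff average of $e^{itS_n}$. After normalization, these averages are almost orthogonal at nearby frequencies $t,t'$. Checking this requires cancellation only at the *small* frequency $t-t'$, where blocking arguments work. Bessel's inequality then gives information at all frequencies.

The averaging is van der Corput's trick, in the spirit of Rudolph [R]. Lemma 4 is the duality argument of the large sieve. Section 2 uses Bernstein blocks. Section 4 uses Dolgopyat's ideas of approximate eigenfunctions and temporal distance [D1].

Constants $c,C>0$ may change from line to line. For $0<\varepsilon\le1$ put $L(\varepsilon)=\log(e/\varepsilon)$.

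## 2. Small frequencies

**Lemma 1.** *Under (D), $F$ is mixing, $ES_n^2=n\sigma^2+O(1)$, and $ES_n^4=O(n^2)$. If $\sigma=0$ then $\Gamma=\mathbb R$. For $f,g\in L^2$ and $s\in\mathbb R$,*
$$E\big[f\,e^{isS_n/\sqrt n}\,g\circ F^n\big]\to e^{-\sigma^2s^2/2}\,Ef\,Eg.\tag3$$

*Proof.* Products span a dense subspace of $L^2$, so (D) gives mixing. It also gives $E(\psi\cdot\psi\circ F^k)=O(k^{-3})$. This yields the formula for $ES_n^2$, and shows that a sum of $\psi\circ F^j$ over any $M$ indices has variance $O(M)$.

If $\sigma=0$, then $S_n$ is bounded in $L^2$. Hence $\psi=\xi-\xi\circ F$ for a real $\xi\in L^2$, and $U_t$ fixes $e^{it\xi}$.

For $j_1\le\dots\le j_4$, applying (D) at the largest gap gives
$$\Big|E\prod_i\psi\circ F^{j_i}\Big|\le C(1+j_4-j_1)^{-3}+C(1+j_2-j_1)^{-3}(1+j_4-j_3)^{-3}.$$
Summing proves the fourth moment bound.

By density, it suffices to prove (3) when $f,g$ are products. Fill $[0,n)$ with blocks of length $\ell=\lfloor\sqrt n\rfloor$, separated from each other and from the ends by gaps of length $\lfloor n^{1/4}\rfloor$. The $O(n^{3/4})$ indices outside the blocks can be discarded, by the variance bound. Then (D) factorizes the expectation with error $o(1)$. There are $(1+o(1))n/\ell$ blocks. By Taylor's formula and the moment bounds, each contributes $1-(\sigma^2s^2/2+o(1))\ell/n$. ∎

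**Lemma 2.** *Assume (D) and $\sigma>0$, and fix $R$. Let $W$ be an $R$-product over $[0,N]$ in which $m$ consecutive factors equal $e^{is\psi}$, where $|s|\le2N^{-1/100}$. Then*
$$|EW|\le Ce^{-cms^2}+CN^{-2}.$$
*Under (D⁺), the same holds for $R=N^p$ with $p$ fixed. The constants depend on $\psi$ only through an upper bound for $\|\psi\|$ and a lower bound for $\sigma$.*

*Proof.* We may assume that $N$ is large and $s\ne0$. Put $\ell=\lfloor\eta/s^2\rfloor$. By Lemma 1,
$$Ee^{isS_\ell}=1-\sigma^2\eta/2+O(\eta^{3/2}+s^2).$$
Fix $\eta$ small, so that $|Ee^{isS_\ell}|\le\vartheta$ for a constant $\vartheta<1$. Put
$$g=\lceil N^{1/200}\rceil\le\ell,\qquad \nu=\min\big(\lfloor m/(2\ell)\rfloor-1,\ \lceil\log^2N\rceil\big).$$
If $\nu<1$, then $ms^2\le4\eta$ and there is nothing to prove.

Among the $m$ indices, place $\nu$ blocks of length $\ell$, separated and surrounded by $\nu+1$ gaps of length $g$. Write the product over the $i$-th gap as $1+Z_i$. Then $|Z_i|\le\zeta$, where $\zeta=O(N^{-1/200})$. Expanding $\prod(1+Z_i)$ writes $EW$ as a sum over sets $\mathcal S$ of gaps.

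The terms with $|\mathcal S|>600$ total at most $\sum_{j>600}((\nu+1)\zeta)^j=O(N^{-2})$.

If $|\mathcal S|\le600$, apply (D) at every gap outside $\mathcal S$. This is allowed because each $Z_i$ is a difference of two products, and the error is $O(\nu N^{-3})$. At least $\nu-1200$ blocks become isolated. So the term is at most $\zeta^{|\mathcal S|}\vartheta^{\nu-1200}+O(\nu N^{-3})$.

Summing gives $|EW|\le C\vartheta^\nu+O(N^{-2})$, and $\vartheta^\nu\le Ce^{-cms^2}+N^{-2}$. ∎

## 3. Proof of Theorem A

Assume $\sigma>0$. Fix $\tau>0$; all frequencies in this section lie in $[-\tau,\tau]$. Fix $f\in\mathcal L$ with $|f|\le1$ and $\|f\|_2>0$. Put
$$w_m^t=\bar f\cdot U_t^mf,\qquad \varphi_m(t)=Ew_m^t,\qquad \delta_K(t)^2=\frac1{K^2}\sum_{0\le j,k<K}|\varphi_{|j-k|}(t)|^2.$$
The index of $\delta$ is always a power of 2.

The number $\delta_K(t)$ is the norm in $L^2(\mu\times\mu)$ of $K^{-1}\sum_{k<K}U_t^kf\otimes\overline{U_t^kf}$. The triangle inequality therefore gives
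$$\delta_{2K}\le\delta_K\le1.\tag4$$
Directly from the definition,
$$K\delta_K^2=\sum_{|m|<K}\Big(1-\frac{|m|}K\Big)|\varphi_{|m|}|^2\quad\text{is nondecreasing in }K\text{ and at least }\|f\|_2^4.\tag5$$

For $m\ge2K$ define
$$e_t=e_t^{m,K}=\frac1{K\delta_K(t)}\sum_{k<K}w_m^t\circ F^k.$$
By invariance of $\mu$, we have $Ee_t=\varphi_m(t)/\delta_K(t)$.

**Lemma 3 (almost orthogonality).** *We have $\|e_t\|_2^2=1+O(m^{-2})$. If $|t-t'|\le m^{-1/100}$, then*
$$|\langle e_t,e_{t'}\rangle|\le\frac{Ce^{-cm(t-t')^2}}{\delta_K(t)\delta_K(t')}+\frac Cm.$$

*Proof.* We have $w_m^t\circ F^k=\overline{U_t^kf}\cdot e^{itS_m}\cdot(U_t^kf)\circ F^m$. Hence, for $j,k<K$,
$$(w_m^t\circ F^j)\,\overline{(w_m^{t'}\circ F^k)}=\bar A\cdot e^{i(t-t')S_m}\cdot A\circ F^m,\qquad A=U_t^jf\cdot\overline{U_{t'}^kf}.$$
Here $A$ is an $R$-product over $[0,K)$, and the whole expression is an $R$-product over $[0,2m]$. The constant $R$ depends only on $f,\psi,\tau$.

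If $t=t'$, then by (D) the expectation is
$$|EA|^2+O(m^{-3})=|\varphi_{|j-k|}(t)|^2+O(m^{-3}).$$
In general, the factors with index in $[K,m)$ equal $e^{i(t-t')\psi}$. So Lemma 2 bounds the expectation by $Ce^{-cm(t-t')^2}+Cm^{-2}$.

Now average over $j,k$ and divide by $\delta_K(t)\delta_K(t')$, which is at least $c/m$ by (5). ∎

**Lemma 4 (large sieve).** *Let $m\ge2K$. Let $\mathcal E$ be a measurable set of diameter at most $m^{-1/100}$ on which $\delta_K\ge\varepsilon$. Then*
$$\int_{\mathcal E}\frac{|\varphi_m|^2}{\delta_K^2}\,dt\le\frac{CL(\varepsilon)}{\sqrt m}.$$

*Proof.* By Lemma 3,
$$\Lambda:=\sup_{t\in\mathcal E}\int_{\mathcal E}|\langle e_t,e_{t'}\rangle|\,dt'\le C\int_{\mathbb R}\min(1,\varepsilon^{-2}e^{-cms^2})\,ds+\frac Cm\le\frac{CL(\varepsilon)}{\sqrt m}.$$
Let $\mathcal J=\int_{\mathcal E}|Ee_t|^2dt$ be the integral to be bounded. Cauchy–Schwarz and Schur's test give
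$$\mathcal J=E\int_{\mathcal E}\overline{Ee_t}\;e_t\,dt\le\Big\|\int_{\mathcal E}\overline{Ee_t}\;e_t\,dt\Big\|_2\le(\Lambda\mathcal J)^{1/2}.$$
Hence $\mathcal J\le\Lambda$. ∎

From now on $n$ is large, and $K$ is the power of 2 with $n/4<K\le n/2$.

**Lemma 5 (level sets).** *Let $\mathcal E$ be a measurable set of diameter at most $n^{-1/100}$ on which $\varepsilon\le\delta_K\le2\varepsilon$. Then*
$$\int_{\mathcal E}|\varphi_n|\,dt\le\frac{C\varepsilon^{1/2}L(\varepsilon)}{\sqrt n}.$$

*Proof.* We may assume $\mathcal E\neq\emptyset$, so that $\varepsilon\sqrt K\ge c$ by (5).

For $2\le m<K$, let $H$ be the power of 2 in $(m/4,m/2]$. By (4) and (5), on $\mathcal E$ we have
$$\varepsilon^2\le\delta_H^2\le\min(1,16\varepsilon^2K/m).$$
Lemma 4, applied with $m$ and $H$, gives
$$\int_{\mathcal E}|\varphi_m|^2\le CL(\varepsilon)\,m^{-1/2}\min(1,\varepsilon^2K/m).$$
The sum of these bounds over $m$ is at most $CL(\varepsilon)\varepsilon\sqrt K$. The terms $m=0,1$ contribute $O(1)$, which is absorbed. So (5) gives
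$$\varepsilon^2K|\mathcal E|\le\int_{\mathcal E}K\delta_K^2\le CL(\varepsilon)\,\varepsilon\sqrt K,\qquad\text{that is,}\qquad|\mathcal E|\le\frac{CL(\varepsilon)}{\varepsilon\sqrt n}.$$
By Cauchy–Schwarz and Lemma 4 with $m=n$,
$$\int_{\mathcal E}|\varphi_n|\le2\varepsilon\,|\mathcal E|^{1/2}\big(CL(\varepsilon)/\sqrt n\big)^{1/2},$$
which is the claim. ∎

**Lemma 6 (repulsion).** *Suppose $\delta_K(t),\delta_K(t')\ge\varepsilon$, and put $s=|t-t'|$. Then*
$$s\le C\varepsilon^{-49/4}K^{-1/2}\qquad\text{or}\qquad s\ge c\,\varepsilon^{1/4}.$$

*Proof.* Assume $0<s\le1$. Put $H_0=C_1L(\varepsilon)/s^2$, with $C_1$ large, and $H_1=\min(K,s^{-100})$. Let $H$ be a power of 2 with $H_0\le H\le H_1/64$.

For $2H\le m<64H$, Lemma 3 shows that the Gram matrix of $e_t^{m,H},e_{t'}^{m,H}$ has norm at most $9/8$. Bessel's inequality, applied to the constant function 1, gives
$$\frac{|\varphi_m(t)|^2}{\delta_H(t)^2}+\frac{|\varphi_m(t')|^2}{\delta_H(t')^2}\le\frac98.$$

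For the smaller lags, (5) and (4) give
$$\sum_{|m|<2H}|\varphi_{|m|}|^2\le8H\delta_{4H}^2\le8H\delta_H^2.$$
So these lags contribute at most $\delta_H^2/8$ to the average defining $\delta_{64H}^2$. Therefore
$$\frac{\delta_{64H}(t)^2}{\delta_H(t)^2}+\frac{\delta_{64H}(t')^2}{\delta_H(t')^2}\le\frac{11}8.$$

By the AM–GM inequality, replacing $H$ by $64H$ multiplies $\delta_H(t)\delta_H(t')$ by at most $11/16<64^{-1/12}$. Iterating gives
$$\varepsilon^2\le(128H_0/H_1)^{1/12},$$
which also holds trivially if no step is possible. Thus
$$\min(Ks^2,s^{-98})\le CL(\varepsilon)\varepsilon^{-24}\le C\varepsilon^{-49/2}.$$
The two cases of the minimum give the two alternatives. ∎

**Frequencies where $\delta_K$ is small.** We claim that $\{\delta_K\ge\varepsilon\}$ is covered by $O(\varepsilon^{-1/4})$ intervals of length $n^{-1/100}$.

If $\varepsilon\le n^{-1/25}$, this many intervals cover all of $[-\tau,\tau]$. Otherwise, divide $[-\tau,\tau]$ into $O(\varepsilon^{-1/4})$ pieces shorter than $c\varepsilon^{1/4}$. By Lemma 6, the part of the set in each piece has diameter at most $Cn^{49/100-1/2}=Cn^{-1/100}$. This proves the claim.

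Applying Lemma 5 and summing over dyadic levels, we get
$$\sqrt n\int_{\{\delta_K<\varepsilon\}}|\varphi_n|\le C\sum_{j\ge1}(2^{-j}\varepsilon)^{1/4}L(2^{-j}\varepsilon)\le C\varepsilon^{1/5}.\tag6$$

**Frequencies where $\delta_K$ is large.** The numbers $\varphi_m(t)$ are the Fourier coefficients of the spectral measure of $f$ for the isometry $U_t$. By Wiener's lemma, $\delta_K(t)^2$ tends to the sum of the squares of its atoms. So $\delta_K(t)$ decreases to
$$\delta_\infty(t)=\begin{cases}|E(f\bar\chi_t)|^2,&t\in\Gamma,\\0,&t\notin\Gamma.\end{cases}$$

Letting $K\to\infty$ in Lemma 6 shows that $\Gamma_\varepsilon=\{\delta_\infty\ge\varepsilon\}$ has $O(\varepsilon^{-1/4})$ elements. Hence $\sum_{|\gamma|\le\tau}\delta_\infty(\gamma)<\infty$.

Fix $\varepsilon$. The compact sets $\{\delta_K\ge\varepsilon\}$ decrease to $\Gamma_\varepsilon$, so they eventually lie in any given neighbourhood of it. By Lemma 6, for large $n$ they lie within $M_\varepsilon/\sqrt n$ of $\Gamma_\varepsilon$, with $M_\varepsilon$ independent of $n$.

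For $\gamma\in\Gamma$ we have $e^{i\gamma S_n}=\lambda_\gamma^n\,\chi_\gamma\cdot\bar\chi_\gamma\circ F^n$. So (3) gives, for each $s$,
$$\lambda_\gamma^{-n}\varphi_n(\gamma+s/\sqrt n)\to\delta_\infty(\gamma)e^{-\sigma^2s^2/2}.$$

Take $M\ge M_\varepsilon$. Use bounded convergence on the intervals $|t-\gamma|\le M/\sqrt n$, $\gamma\in\Gamma_\varepsilon$, and use (6) outside them. Let $n\to\infty$, then $M\to\infty$, then $\varepsilon\to0$. We obtain
$$\sqrt n\int_{-\tau}^{\tau}\Big|\varphi_n(t)-\sum_{\gamma\in\Gamma,\,|\gamma|\le\tau}\lambda_\gamma^n\delta_\infty(\gamma)e^{-n\sigma^2(t-\gamma)^2/2}\Big|\,dt\to0.\tag7$$

**Conclusion.** Choose $\tau$ with $\operatorname{supp}\hat v\subset[-\tau,\tau]$. By Fourier inversion,
$$E[\bar f\,v(S_n-u)\,f\circ F^n]=\frac1{2\pi}\int\hat v(t)e^{-itu}\varphi_n(t)\,dt.$$
Insert (7) and use the uniform continuity of $\hat v$. This gives (2) for the pair $(\bar f,f)$. Polarization gives (2) in general, and absolute convergence follows from Cauchy–Schwarz.

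If $\Gamma=\{0\}$, then $\sigma>0$ by Lemma 1. To get (1), assume by linearity that $f,g\ge0$. Apply (2) to Beurling–Selberg functions $v^-\le1_I\le v^+$, which have compactly supported Fourier transforms and $\int(v^+-v^-)$ arbitrarily small. ∎

## 4. Proof of Theorem B

### 4.1. Non-integrability without the Federer property

Starting from $x\in Y$, choose inverse branches $a=(h_1,h_2,\dots)$ successively, moving from $y$ to $hy$ with probability $J(hy)$. Let $\mathbb P_x$ be the law of $a$. If $x$ has law $\mu_Y$, so does $h_j\cdots h_1x$.

Bounded distortion gives $\mathbb P_x\le C\mathbb P_y$ for all $x,y$. It also bounds the conditional probability that $h_j=h$, given the earlier letters, by $C\mu_Y(hY)$.

Fix a $\mu_Y$-typical point $x_0$, and write $\mathbb P=\mathbb P_{x_0}$, with expectation $\mathbb E$. Call $a$ *admissible* if $\sum_jr(h_j)\kappa^{-j}<\infty$. This holds almost surely. For admissible $a$ put
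$$G_a(x)=\sum_{j\ge1}\big[\phi_Y(h_j\cdots h_1x)-\phi_Y(h_j\cdots h_1x_0)\big].$$
The $j$-th term has $C^1$ norm $O(r(h_j)\kappa^{-j})$, so $G_a$ is $C^1$ with bounded derivative.

For independent $a,a'$ of law $\mathbb P$, define a pseudometric on $Y$ and its mean:
$$D_k(x,y)=\mathbb E\big|e^{ik(G_a-G_{a'})(x)}-e^{ik(G_a-G_{a'})(y)}\big|,\qquad\Theta(k)=\iint D_k\,d\mu_Y\,d\mu_Y.$$

**Lemma 7.** *For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that $\Theta(k)\ge c_\varepsilon|k|^{-\varepsilon}$ for all integers $k\ne0$.*

*Proof.* **Step 1: constant rank.** Let $\mathcal G$ be the set of differences $G_a-G_{a'}$ with $a,a'$ admissible. Let $V(x)$ be the span of $\{dG(x):G\in\mathcal G\}$. For $h\in\mathcal H$,
$$G_{(h,a)}=\phi_Y\circ h+G_a\circ h+\text{const}.\tag8$$
So $G\circ h\in\mathcal G+\mathbb R$ for $G\in\mathcal G$, and hence $\dim V(hx)\le\dim V(x)$.

The set where $\dim V$ is maximal is open. By full support and contraction, every nonempty open set contains a cylinder $h_n\cdots h_1(Y)$. Therefore $\dim V$ is a constant $\rho$.

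If $\rho=0$, all the $G_a$ coincide, and (8) contradicts the hypothesis on $\phi$. (This is the argument of [G1, Appendix A.2].) So $\rho\ge1$.

Choose $Q=(G^1,\dots,G^\rho)$ with $G^i\in\mathcal G$ having independent differentials at an interior point. Complete $Q$ to $C^1$ coordinates on an open cube, and let $O$ be a smaller closed cube. On the open cube, every $G\in\operatorname{span}\mathcal G$ is a $C^1$ function of $Q$. Put $q(x,y)=\max_i|G^i(x)-G^i(y)|$. Then
$$|G(x)-G(y)|\le C\|dG\|_\infty\,q(x,y)\qquad(x,y\in O).\tag9$$

Let $h$ be a composition of branches with $h(Y)\subset O$. On the open cube, $Q\circ h=\Phi_h\circ Q$ for a $C^1$ map $\Phi_h$. Its derivative is invertible, because $Q\circ h$ is a submersion. By compactness there is $c_h>0$ such that
$$q(hx,hy)\ge c_h\,q(x,y)\qquad\text{if }x,y\in O\text{ and }q(x,y)\le c_h.\tag{10}$$

**Step 2: a lower bound for $D_k$.** For each $i$, the function $G_a-G_{a'}$ lies in any given $C^1$ neighbourhood of $G^i$ with positive probability. Indeed, prescribe the first $n$ letters of $a$ and $a'$; the remaining tails have expected $C^1$ norm $O(\kappa^{-n})$.

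For a small enough neighbourhood, (9) shows that the increments of $G_a-G_{a'}$ and of $G^i$ between $x,y\in O$ differ by at most $q(x,y)/2$. Choosing the $i$ that attains $q(x,y)$, we get
$$D_k(x,y)\ge c|k|\,q(x,y)\qquad\text{if }x,y\in O\text{ and }q(x,y)\le1/|k|.\tag{11}$$

**Step 3: reaching the scale $1/|k|$.** Fix $\eta>0$, and fix a word whose composition maps $Y$ into $O$. This word occurs almost surely in $a$. Stopping at its first occurrence, we find a finite prefix-free set $\mathcal W$ of words, each mapping $Y$ into $O$, such that
$$\mathbb P_x(a\text{ begins with a word of }\mathcal W)\ge1-\eta\qquad\text{for all }x.$$

Choose balls $B,B'\subset O$ such that $q$ is bounded below on $B\times B'$ by a positive constant. Take them so small and so close that, for $(x,y)\in B\times B'$, we have $q\le\min_{h\in\mathcal W}c_h$ at $(x,y)$ and at all its images under compositions of branches.

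Let $x,y$ be independent with law $\mu_Y$, and let $a$ have law $\mathbb P_x$. Put $x_j=h_j\cdots h_1x$ and $y_j=h_j\cdots h_1y$. Both have laws at most $C\mu_Y$. The triangle inequality through a third point of law $\mu_Y$ shows that the expectation of $D_k(x_j,y_j)$ is at most $C\Theta(k)$.

Put $n=\lceil C_0\log(2|k|)\rceil$. Here $C_0$, independent of $\eta$, is so large that $q(x_j,y_j)\le1/|k|$ for all $j\ge n$. With probability at least $c_\eta(1-\eta)^n$, we have $(x,y)\in B\times B'$ and $a$ begins with $n$ words of $\mathcal W$.

On this event, inspect $q(x_j,y_j)$ at time $0$ and at the ends of these words. At the first of these times at which $q\le1/|k|$, we have $q\ge c_\eta/|k|$, by (10) and the choice of the balls. This time is at most $C_\eta n$. Using (11) and summing over $j\le C_\eta n$, we obtain
$$n\,\Theta(k)\ge c_\eta(1-\eta)^n.$$
Taking $\eta$ small proves the lemma. ∎

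### 4.2. Decay of Fourier modes

Let $Z=\{(y,i):0\le i<r(y)\}$ be the tower over $T_Y$. Write $U$ for its map, $m$ for its invariant probability, $P$ for its transfer operator, and $\pi(y,i)=T^iy$. Give $Z$ the metric $\kappa^{-s}$, where $s$ is the separation time counted in returns to the base, with $s=0$ on different partition elements. By assumption 3, $\pi$ is Lipschitz. We write $\phi$ for $\phi\circ\pi$.

Put $d_0=\gcd r$, and let $Z_j$ be the union of the levels congruent to $j$ modulo $d_0$. Since $T^{d_0}$ is ergodic, each measure $m_j=d_0\,m|_{Z_j}$ projects to $\tilde\mu$.

Fix a Hölder exponent $\alpha$. Young's theorem on towers [Y, Theorem 3], applied to $U^{d_0}$, gives for $u$ supported in $Z_0$ and every $q$
$$\Big\|P^nu-d_01_{Z_n}\int u\,dm\Big\|_1\le C_q\,n^{-q}\|u\|_\alpha.\tag{12}$$

Put $P_ku=P(e^{-ik\phi}u)$. Inverse branches of $U$ do not increase distances and have bounded distortion. Hence $\|P_k^nu\|_\alpha\le C(1+|k|n)\|u\|_\alpha$.

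Call a quantity *negligible* if it is $O(N^{-q})$ for every $q$.

**Lemma 8.** *Fix $p$. The norm $\|P_k^nu\|_2$ is negligible, uniformly over $0<|k|\le N^p$, $n\ge\frac12N^{1/200}$, and $u$ supported in $Z_0$ with $\|u\|_\alpha\le N^p$.*

*Proof.* The norms decrease with $n$, so assume $n\le N$. Suppose that $\|P_k^nu\|_2>N^{-q}$, with $q$ fixed and $N$ large. Let $\ell\asymp N^{1/400}$ be a multiple of $d_0$, and put $\eta=N^{-1/1000}$. Norms below refer to $m_0$.

By the pigeonhole principle, there is a multiple $j\le n-\ell$ of $\ell$ such that
$$v=P_k^ju/\|P_k^ju\|_2\qquad\text{and}\qquad v'=P_k^\ell v$$
satisfy $1-\|v'\|_2^2=O(N^{-1/400}\log N)$. Also $\|v\|_\alpha\le N^{O(1)}$. With $\phi_\ell=\sum_{i<\ell}\phi\circ U^i$, we get
$$\|e^{-ik\phi_\ell}v-v'\circ U^\ell\|_2^2=1-\|v'\|_2^2\le\eta^2.$$

Taking moduli and applying $P^\ell$ gives $\|P^\ell|v|-|v'|\|_2\le\eta$. By (12) and the bound on $\sup|v|$, the function $P^\ell|v|$ is constant on $Z_0$ up to a negligible $L^2$ error. Hence $\||v'|-1\|_2=O(\eta)$.

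Write $v'=|v'|w$ with $|w|=1$. Then $\|v-e^{ik\phi_\ell}\,w\circ U^\ell\|_1=O(\eta)$. Let $z_a(x)$ be the $\ell$-th preimage of $(x,0)$ along $a$. Restrict to the preimage of the base and use $\mathbb P\le C\mathbb P_x$:
$$\int_Y\mathbb E\big|v(z_a(x))-e^{ik\phi_\ell(z_a(x))}w(x)\big|\,d\mu_Y(x)=O(\eta).$$

Outside an event of negligible probability, the first $\ell$ letters of $a$ have $r\le\sqrt\ell$. Then $z_a$ involves at least $\sqrt\ell$ letters. So $v(z_a(x))-v(z_a(x_0))$ is negligible, and
$$|\phi_\ell(z_a(x))-\phi_\ell(z_a(x_0))-G_a(x)|\le C\sum_{i\ge\sqrt\ell}r(h_i)\kappa^{-i}.$$
The right side has negligible expectation. Therefore, with $c_a=(ve^{-ik\phi_\ell})(z_a(x_0))$,
$$\int_Y\mathbb E\,|c_a-e^{ikG_a(x)}w(x)|\,d\mu_Y(x)=O(\eta).$$

Use this for the four pairs $(a,x),(a,y),(a',x),(a',y)$ to eliminate $c_a$, $c_{a'}$ and $w$. We get $\Theta(k)=O(\eta)$. Since $|k|\le N^p$, this contradicts Lemma 7 for large $N$. ∎

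### 4.3. Verification of (D⁺)

Let $\hat P$ be the transfer operator of $(z,\omega)\mapsto(Uz,\omega+\phi(z))$. It acts on the $k$-th Fourier mode in $\omega$ as $P_k$.

Take $A,B$ as in (D⁺), with $A$ the earlier product. By adding factors equal to 1, we may assume that $A$ is a product over $[0,n_1]$ with $d_0\mid n_1$. Then $B=B_0\circ F^{n_1+n}$, where $|B_0|\le1$ and $n\ge\frac12N^{1/200}$. Lifting the functions to $Z\times\mathbb S^1$,
$$E(AB)=\int\hat P^nv\cdot B_0\,dm\,d\omega,\qquad v=\hat P^{n_1}(d_01_{Z_0}A).$$

Inverse branches of length $j$ of the lifted skew-product are $C(1+j)$-Lipschitz and have bounded distortion. Hence $\|v\|_\alpha\le CN^{p+2}$. So a Fejér mean of $v$ in $\omega$, of degree $N^{O(1)}$, approximates $v$ uniformly within $N^{-3}$.

By Lemma 8, the nonzero modes of this mean contribute a negligible amount. By (12), the zero mode contributes $EA\cdot\int B_0\,dm_n\,d\omega=EA\,EB$, up to a negligible error. ∎

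## 5. Proof of Theorem C

By [G1, §6.2], the Farey skew-product satisfies the hypotheses of Theorem B, after rescaling the circle. So (D⁺) holds.

Let $P$ now denote the Markov operator of the walk, which is the transfer operator of $F$. The same section proves $\|P^nf-Ef\|_\infty\le C\theta^n\|f\|_{C^6}$ with $\theta<1$. By smoothing, this also holds for the Hölder norm $\|f\|$, with another $\theta<1$. In particular, $F$ is exact.

By Lemma 1, the asymptotic covariance $\Sigma$ is positive definite. So Lemma 2 applies to the projections of $\psi$, uniformly over unit directions.

For $|t|\le\tau$ put $P_tf=P(e^{i\langle t,\psi\rangle}f)$. Then $P_t^n1(z)$ is the characteristic function of the sum started at $z$. The functions $b_n(t)=\|P_t^n1\|_\infty$ are continuous in $t$ and nonincreasing in $n$.

Compositions of $j$ branches are $C(1+j)$-Lipschitz, so $\|P_t^nf\|\le C(1+n)^2\|f\|$. Consequently
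$$b_{n+m}(t)\le\big\|P^m|P_t^n1|\big\|_\infty\le\|P_t^n1\|_1+C\theta^m(1+n)^2.\tag{13}$$

**Step 1: $b_n(t)\to0$ for $t\ne0$.** We have $P_t=U_{-t}^*$. So $\|P_t^n1\|_2$ tends to the norm of the projection of $1$ onto $\mathcal K=\bigcap_nU_{-t}^nL^2$.

For $v,v'\in\mathcal K$, the function $v\bar v'$ is tail-measurable, hence constant. So if $\mathcal K\ne0$, it is a $U_{-t}$-invariant line, which contradicts aperiodicity. Thus $\|P_t^n1\|_2\to0$, and (13) with $m=n$ finishes the step.

**Step 2: repulsion.** We claim that if $b_n(t),b_n(t')\ge\varepsilon$ and $s=|t-t'|$, then
$$ns^2\le CL(\varepsilon)\qquad\text{or}\qquad s\ge c\,\varepsilon^{1/(2d)}.\tag{14}$$

Suppose that $0<s<c\varepsilon^{1/(2d)}$, with $c$ small. Put $N=\lfloor s^{-3}\rfloor$ and $m=\lceil M/s^2\rceil$, where $M$ is a large constant chosen before $c$. For $j+2m\le\min(n,N)$, the functions
$$u=P_t^j1/b_j(t),\qquad u'=P_{t'}^j1/b_j(t')$$
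have modulus at most 1 and norm $N^{O(1)}$.

Let $w=P_{t-t'}^m(u\bar u')$. Lemma 2 under (D⁺) gives
$$\|w\|_2^2=E\big[u\bar u'\,e^{i\langle t-t',S_m\rangle}\,\bar w\circ F^m\big]\le1/64.$$

Random variables $\zeta,\zeta'$ of modulus at most 1 satisfy $|\mathbb E\zeta|+|\mathbb E\zeta'|\le(2+2|\mathbb E\zeta\bar\zeta'|)^{1/2}$. Apply this to the walk from each starting point, and integrate:
$$\|P_t^mu\|_1+\|P_{t'}^mu'\|_1\le(2+2\|w\|_2)^{1/2}\le3/2.$$
Since $\theta^mN^2/\varepsilon$ is small, (13) gives
$$\frac{b_{j+2m}(t)}{b_j(t)}+\frac{b_{j+2m}(t')}{b_j(t')}\le\frac85.$$

So the product $b_j(t)b_j(t')$ shrinks by a factor $(4/5)^2$ every $2m$ steps. Hence $s^2\min(n,N)\le CL(\varepsilon)$. But $s^2N\asymp1/s$, while $L(\varepsilon)=O(\log(1/s))$. For small $c$ the minimum must therefore be $n$. This proves (14).

**Step 3: conclusion.** By (14), the set $\{b_n\ge\varepsilon\}$ has measure at most $C\varepsilon^{-1/2}(L(\varepsilon)/n)^{d/2}$. Summing over dyadic levels gives
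$$n^{d/2}\int_{\{b_n<\varepsilon\}}b_n\le C\varepsilon^{1/3}.$$

For fixed $\varepsilon$, the compact sets $\{b_n\ge\varepsilon\}$ decrease to $\{0\}$ by Step 1. By (14), they eventually lie in $|t|\le M_\varepsilon/\sqrt n$.

For $t=s/\sqrt n$ with $s\in\mathbb R^d$ fixed, and $g=\lceil n^{1/4}\rceil$, we have uniformly in the starting point
$$P_t^n1=P^gP_t^{n-g}1+o(1)=E(P_t^{n-g}1)+o(1)\to e^{-\langle s,\Sigma s\rangle/2},$$
by (3). Therefore
$$n^{d/2}\int_{|t|\le\tau}\big\|P_t^n1-e^{-n\langle t,\Sigma t\rangle/2}\big\|_\infty\,dt\to0.$$
Fourier inversion and approximation of $1_I$ from above and below finish the proof, as in Section 3. ∎

## 6. Proof of Theorem D

Take a Lipschitz partition of unity $(\varrho_i)$ subordinate to the charts. Let $\mathcal M_\varepsilon B=\sum_i\varrho_iB_i$, where $B_i$ is the mollification of $B$ at scale $\varepsilon$ in the $i$-th chart. Fix a small Hölder exponent. If $|B|\le1$, then $|\mathcal M_\varepsilon B|\le1$ and $\mathcal M_\varepsilon B$ has Hölder norm $O(1/\varepsilon)$.

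Suppose $|A|,|B|\le1$. Suppose also that $A$ is Hölder along horizontal plaques and $B$ along vertical plaques, both with constant $\Lambda\ge1$. We claim that
$$|E[A(B-\mathcal M_\varepsilon B)]|+|E[(A-\mathcal M_\varepsilon A)B]|\le C\Lambda\varepsilon^c.\tag{15}$$
In a chart, let $H$ be the product of $A$, $\varrho_i$ and the density of $\mu$. For $|x'|,|y'|\le\varepsilon$, up to errors $O(\Lambda\varepsilon^c)$,
$$\int H(x,y)B(x+x',y+y')\approx\int H(x,y)B(x+x',y)=\int H(x-x',y)B(x,y)\approx\int HB.$$
Averaging over $(x',y')$ bounds the first term of (15). The second term is symmetric.

After a time shift, (D⁺) concerns $E[A\cdot B\circ F^n]$. Here $A$ and $B$ are $N^p$-products over $[-N,0]$ and $[0,N]$, and $N^{1/200}\le n\le N$.

The function $A\circ F^{-n}$ is horizontally Hölder and $B$ is vertically Hölder, with constants $N^{O(1)}$. By (15), we may replace $B$ by $B'=\mathcal M_\varepsilon B$ with error $O(N^{-3})$, where $\varepsilon=N^{-O(1)}$.

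Now $B'\circ F^n$ is vertically Hölder with constant $N^{O(1)}$. So we may likewise replace $A$ by $A'=\mathcal M_{\varepsilon'}A$, where $\varepsilon'=N^{-O(1)}$. The means also change by $O(N^{-3})$, by (15) with one function equal to 1.

Both $A'$ and $B'$ have Hölder norm $N^{O(1)}$. Exponential mixing bounds their correlation at time $n$ by $N^{O(1)}\theta^n=O(N^{-3})$. This proves (D⁺).

It remains to check the examples. The first two are affine maps of compact homogeneous spaces, whose derivative is a fixed automorphism of the Lie algebra. The generalized eigenspaces with eigenvalues of modulus $>1$, and those with modulus $\le1$, span two complementary subalgebras. These define smooth transverse invariant foliations, with at most polynomial growth in backward and forward time respectively. This gives product charts. Exponential mixing is [GS, Theorem 1.1] for ergodic nilmanifold automorphisms, including tori. For frame flows it is the decay of matrix coefficients [KM].

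For a contact Anosov flow, use local product coordinates for the strong unstable and weak stable foliations. Classically, their holonomies are Hölder with Hölder Jacobians, so these are product charts. Exponential mixing for Hölder functions is Liverani's theorem [L]. ∎
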